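\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,bbm,hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\hat}{\widehat}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[Ground States of the Bose--Hubbard Model]{On Ground States of the Bose--Hubbard Model: Condensation at Every Coupling Above Six Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the Bose--Hubbard model with nearest-neighbor hopping on $\ZZ^d$. For $d\geq 7$ and every strength of the repulsion, we prove that the ground state exhibits Bose--Einstein condensation in the thermodynamic limit at all densities outside a closed set of measure zero. The proof uses neither a small parameter nor reflection positivity in space. One of its estimates holds for all $d\geq 3$ and shows, at every coupling and density, that a condensate can only form in the constant mode and cannot be spread over small momenta.
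\end{abstract}

\maketitle

\section{Introduction and Main Results}

Bogoliubov's theory of the interacting Bose gas \cite{Bogoliubov} rests on the assumption that the condensate of the ideal gas survives the interaction. In the variational version of the theory, studied by Napi\'orkowski, Reuvers and Solovej \cite{NRS}, this assumption becomes a theorem, and it does so without any smallness condition. Oldenburg \cite{Oldenburg} even showed that the condensate of any minimizer at zero temperature contains the majority of the particles, however strong the repulsion is. The lattice version of the functional also has a condensate at every coupling, as proved by Mokrza\'nski and Napi\'orkowski \cite{MN}. All these statements concern quasi-free states, and they raise the question of whether the true many-body ground state condenses at every coupling.

For the Bose--Hubbard model, the expected answer goes back to Fisher, Weichman, Grinstein and Fisher \cite{FWGF}. Strong repulsion produces a Mott insulator at integer density (see \cite{FFU} for rigorous results), but at every other density the ground state should condense in dimension $d\geq 2$, for any strength of the repulsion. In particular, there should be no compressible phase without a condensate.

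Proofs of condensation in the thermodynamic limit have required a special symmetry, a small parameter or a mean-field structure. Reflection positivity applies to hard-core bosons at half filling \cite{DLS,KLS,ALSSY}. For the continuum gas at small density, a proof has recently been given in \cite{OpenAI}. The Bose--Hubbard model with hopping of infinite range was solved in \cite{BruDorlas}. When the coordination number tends to infinity, the ground state energy converges to the minimum of the Gutzwiller functional \cite{FPP}, whose phase diagram was determined in \cite{FLPP}. Convergence of the energy does not, however, give long-range order on any fixed lattice.

Here we prove the prediction for almost every density in each fixed dimension $d\geq 7$. Let $\Lambda=(\ZZ/L\ZZ)^d$, where $L\geq 4$ is always even, and let $V=L^d$. For $U>0$, the Hamiltonian on the bosonic Fock space over $\ell^2(\Lambda)$ is
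\begin{equation}\label{eqH}
H\coloneqq \sum_{\{x,y\}}(a_x-a_y)^*(a_x-a_y)+\frac U2\sum_{x}n_x(n_x-1),\qquad n_x\coloneqq a_x^*a_x,
\end{equation}
where the first sum runs over nearest-neighbor edges. By the Perron--Frobenius theorem, $H$ has a unique positive normalized ground state $\psi_N$ with $N$ particles. We call its energy $E_N$. Its momentum distribution and its condensate density are
\begin{equation}
\gamma(p)\coloneqq\langle\psi_N,\hat a_p^*\hat a_p\psi_N\rangle,\qquad
\rho_0(L,N)\coloneqq\frac{\gamma(0)}{V}=\frac1{V^2}\sum_{x,y\in\Lambda}\langle\psi_N,a_x^*a_y\psi_N\rangle,
\end{equation}
where $\hat a_p=V^{-1/2}\sum_xe^{-\ii p\cdot x}a_x$ and $p\in(2\pi/L)\ZZ^d\cap(-\pi,\pi]^d$.

\begin{theorem}[Condensation at every coupling]\label{theoremBEC}
Let $d\geq 7$ and $U>0$. There is a closed set $\EE\subset[0,\infty)$ of Hausdorff dimension at most $2/(d-4)$, and hence of Lebesgue measure zero, such that
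\begin{equation}
\liminf_{\substack{L\to\infty\\ N/L^d\to\rho}}\rho_0(L,N)>0\qquad\text{for every }\rho\in[0,\infty)\setminus\EE.
\end{equation}
\end{theorem}

Some exceptional set has to be allowed because of the Mott insulator. The theorem falls short of the full conjecture in two respects: it does not cover $2\leq d\leq 6$, and we do not prove that $\EE$ consists of integers.

Part of the argument works in three dimensions as well. It shows that generalized condensation, meaning macroscopic occupation of arbitrarily small neighborhoods of $p=0$, is the same as macroscopic occupation of $p=0$.

\begin{theorem}[No condensation into nonzero small momenta]\label{theoremIR}
Let $d\geq 3$, $U>0$ and $\bar\rho>0$. There is a constant $C$ such that for all $L$, all $N\leq\bar\rho V$ and all $P>0$,
\begin{equation}
\frac1V\sum_{0<\abs p\leq P}\gamma(p)\leq CP^{(d-2)/(d+2)}.
\end{equation}
\end{theorem}

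The proof of Theorem \ref{theoremBEC} compares a lower and an upper bound on the one-particle Green function $G(x,t)$ in imaginary time. For the lower bound, we superimpose the world lines of two ground states whose chemical potentials differ by $\delta$. Exchanging a path between them bounds the difference of their densities by the product of the $\ell^2$ norms of their Green functions at time $1/\delta$. Thus the density can only change at a positive rate if $\norm{G(\cdot,t)}_2^2$ is at least of order $1/t$.

The upper bound contains the main new idea. We add a particle to the ground state and follow its charge in imaginary time. A reflection argument shows that, across every hyperplane, the gradient of this charge is bounded by the currents that it generates, with a constant independent of $U$. The charge therefore spreads at least diffusively, which confines $G(\cdot,t)$ essentially to momenta $\abs p\lesssim t^{-1/2}$. A sum rule limits how fast each Fourier mode can decay. If there is no condensate, these two facts give $\norm{G(\cdot,t)}_2^2\lesssim t^{2-d/2+\epsilon}$, which is much smaller than $1/t$ for $d>6$.

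Several of the tools are adapted from earlier work. The positivity in Lemma \ref{lemmapositivity} is the method of duplicate variables \cite{Ginibre}. It was applied to the Bose--Hubbard model by Miyao \cite{Miyao} (see also \cite{FLPP}), and its combination with a reflection goes back to Messager and Miracle-Sol\'e \cite{MMS}. Section \ref{sectiondoubled} uses loops of the kind introduced in \cite{AN} and a switching argument in the tradition of \cite{Aizenman}, where the square summability of the two-point function also plays a central role. The closest work in this direction is that of Heeney, Lis, Ryan and Ueltschi \cite{HLRU}, who use switching to prove Simon--Lieb and Messager--Miracle-Sol\'e inequalities for hard-core bosons.

\section{Preliminaries}

We start with a change of basis that will be used twice. Let $\Gamma$ be a finite graph with an involutive automorphism $\theta$. Suppose that its vertex set is a disjoint union $\Gamma_-\cup\theta\Gamma_-$ and that every edge between the two halves has the form $\{x,\theta x\}$. For $x\in\Gamma_-$, put
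\begin{equation}\label{eqmodes}
s_x\coloneqq\frac{a_x+a_{\theta x}}{\sqrt2},\qquad b_x\coloneqq\frac{a_x-a_{\theta x}}{\sqrt2},\qquad c_x\coloneqq-\ii b_x.
\end{equation}
The operators $s_x$ and $c_x$ satisfy the canonical commutation relations. By the \emph{folded basis} we mean the orthonormal basis obtained by normalizing the vectors $\prod_x(s_x^*)^{k_x}(c_x^*)^{l_x}\Omega$, where $\Omega$ is the vacuum. In this basis, $s_x$, $c_x$ and their adjoints have nonnegative entries.

\begin{lemma}[Positivity]\label{lemmapositivity}
Let $H$ be the Hamiltonian \eqref{eqH} on $\Gamma$. In the folded basis, $H$ is real and its off-diagonal entries are nonpositive. Hence $e^{-tH}$ has nonnegative entries for $t\geq0$.
\end{lemma}
\begin{proof}
An edge $\{x,y\}\subset\Gamma_-$ and its mirror image together contribute
\[
(s_x-s_y)^*(s_x-s_y)+(c_x-c_y)^*(c_x-c_y),
\]
and an edge $\{x,\theta x\}$ contributes the diagonal operator $2c_x^*c_x$. The operator $m_x\coloneqq n_x+n_{\theta x}=s_x^*s_x+c_x^*c_x$ is diagonal, and $a_xa_{\theta x}=(s_x^2+c_x^2)/2$. So the interaction at $x$ and $\theta x$ equals
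\[
\frac U2m_x(m_x-1)-Un_xn_{\theta x}=\frac U2m_x(m_x-1)-\frac U4(s_x^2+c_x^2)^*(s_x^2+c_x^2).
\]
Each of these terms has the stated sign.
\end{proof}

The first application is an overlap argument of the type used in \cite{LiebMattis}.

\begin{lemma}[Convexity of the energy]\label{lemmaconvexity}
For all $N\geq1$, we have $E_{N+1}+E_{N-1}\geq2E_N$.
\end{lemma}
\begin{proof}
Let $\Gamma$ consist of two disjoint copies of $\Lambda$, exchanged by $\theta$. The space of $\theta$-invariant states with $2N$ particles is spanned by the folded basis vectors with $2N$ particles and $\sum_xl_x$ even. By Lemma \ref{lemmapositivity}, the lowest eigenvalue $E$ of the Hamiltonian on this space has an eigenvector $\Phi$ with nonnegative entries. The vector
\[
\Big(\Big(\sum_xs_x^*\Big)^2+\Big(\sum_xc_x^*\Big)^2\Big)^N\Omega=2^N\Big(\sum_xa_x^*\Big)^N\Big(\sum_xa_{\theta x}^*\Big)^N\Omega
\]
has strictly positive entries on this space, and it has exactly $N$ particles in each copy. It is not orthogonal to $\Phi$, so $E\geq2E_N$. The trial state $\psi_{N+1}\otimes\psi_{N-1}+\psi_{N-1}\otimes\psi_{N+1}$ gives $E\leq E_{N+1}+E_{N-1}$.
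\end{proof}

Given $L$ and $N$, we write $\psi=\psi_N$, $\rho=N/V$, $\rho_0=\rho_0(L,N)$ and
\begin{equation}
\mu\coloneqq E_{N+1}-E_N,\qquad K\coloneqq H-E_N-\mu(\NN-N),
\end{equation}
where $\NN$ is the number operator. Then $K\psi=0$, and Lemma \ref{lemmaconvexity} shows that $K\geq0$ on the whole Fock space. For $t\geq0$, the Green functions for a particle and for a hole are
\begin{equation}
G^+(x,t)\coloneqq\langle\psi,a_xe^{-tK}a_0^*\psi\rangle,\qquad G^-(x,t)\coloneqq\langle\psi,a_x^*e^{-tK}a_0\psi\rangle.
\end{equation}
They are invariant under the lattice symmetries that fix the origin. They are nonnegative, since all factors have nonnegative entries in the usual occupation basis. Their Fourier transforms
\[
\hat G^+(p,t)=\langle\psi,\hat a_pe^{-tK}\hat a_p^*\psi\rangle,\qquad\hat G^-(p,t)=\langle\psi,\hat a_p^*e^{-tK}\hat a_p\psi\rangle
\]
are nonnegative too. Therefore
\begin{equation}\label{eqbasicG}
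0\leq G^\pm(x,t)=\frac1V\sum_p\cos(p\cdot x)\hat G^\pm(p,t)\leq G^\pm(0,t)\leq\rho+1.
\end{equation}

\begin{lemma}[Sum rule]\label{lemmasumrule}
We have $0\leq\mu\leq2U\rho$. With $C_0\coloneqq4d+2U\rho$, we have for all $p$ and $0\leq t\leq t'$
\begin{equation}\label{eqsumrule}
0\leq\hat G^\pm(p,t)-\hat G^\pm(p,t')\leq C_0(t'-t).
\end{equation}
\end{lemma}
\begin{proof}
Since $E_0=E_1=0$, convexity gives $\mu\geq0$. The usual double commutator is
\[
\langle\psi,\hat a_pK\hat a_p^*\psi\rangle+\langle\psi,\hat a_p^*K\hat a_p\psi\rangle=\langle\psi,[\hat a_p,[K,\hat a_p^*]]\psi\rangle=2\sum_{i=1}^d(1-\cos p_i)+2U\rho-\mu.
\]
Both terms on the left are nonnegative. Taking $p=0$ gives $\mu\leq2U\rho$, and \eqref{eqsumrule} follows from $0\leq e^{-tK}-e^{-t'K}\leq(t'-t)K$.
\end{proof}

\section{Doubled Problem}\label{sectiondoubled}

In this section we compare two ground states with the same $d$ and $U$, which may live on tori of different sizes. An index $\sigma\in\{1,2\}$ labels the objects belonging to each of them: the torus $\Lambda_\sigma$ of side $L_\sigma$, the density $\rho_\sigma$, the chemical potential $\mu_\sigma$, the operators $a_{\sigma,x}$ and the Green functions $G_\sigma^\pm$. We combine the latter into
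\begin{equation}
\GG_\sigma(x,t)\coloneqq
\begin{cases}
G_\sigma^+(x,t)&\text{for }t>0,\\
G_\sigma^-(x,-t)&\text{for }t<0.
\end{cases}
\end{equation}
Let $B=\{-r,\dots,r\}^d$ with $2r+3\leq\min(L_1,L_2)$, regarded as a subset of both tori. Let $\partial B$ be the set of ordered pairs $(y,z)$ of nearest neighbors in $\ZZ^d$ of which exactly one lies in $B$.

\begin{theorem}[Comparison of densities]\label{theoremcomparison}
For every $T>0$,
\begin{equation}\label{eqcomparison}
\begin{split}
\rho_1-\rho_2\leq e^{\abs{\mu_1-\mu_2}T}\bigg(&\sum_{t=\pm T}\sum_{y\in B}\GG_1(y,-t)\GG_2(y,t)\\
&+\int_{-T}^Tdt\sum_{(y,z)\in\partial B}\GG_1(y,-t)\GG_2(z,t)\bigg).
\end{split}
\end{equation}
\end{theorem}

\begin{proof}
We represent both systems by one family of oriented curves. Closed curves inside the box do not contribute to $\rho_1-\rho_2$, and the other curves are counted by products of Green functions.

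Step 1: Let $M$ be the total number of particles and $E$ the sum of the two ground state energies. The tensor product $\Psi$ of the two ground states is a state of $M$ bosons on the disjoint union of $\Lambda_1$ and $\Lambda_2$. We regard it as a nonnegative symmetric function of $M$ variables $(x_i,\sigma_i)$, and we call $\sigma_i\in\{1,2\}$ the color and $x_i\in\Lambda_{\sigma_i}$ the position of particle $i$. Positions in the two copies of $B$ are identified, and no others are. Thus a position outside $B$ determines the color.

On symmetric functions, the sum of the two Hamiltonians minus $E$ agrees with
\begin{equation}\label{eqHtilde}
\widetilde H\coloneqq W-\sum_iA_i-\frac U2\sum_{i<j}\one_{\{x_i=x_j\in B\}}Q_{ij},\qquad W\coloneqq2dM-E+U\sum_{i<j}\one_{\{x_i=x_j\}}.
\end{equation}
Here $A_i$ is the adjacency matrix of the disjoint union acting on particle $i$, and $Q_{ij}$ acts on the colors of $i$ and $j$ with kernel $\one_{\{\sigma_i\neq\sigma_j\}}\one_{\{\sigma_i'\neq\sigma_j'\}}$. Indeed, where $x_i=x_j\in B$, a symmetric function is invariant under the exchange of $\sigma_i$ and $\sigma_j$. There $Q_{ij}/2$ acts as multiplication by $\one_{\{\sigma_i\neq\sigma_j\}}$, which cancels the interaction between different colors contained in $W$.

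Expand $1=\langle\Psi,e^{-2T\widetilde H}\Psi\rangle$ in the Dyson series around $W$. This gives a probability measure $\mathbb P$ on histories of the $M$ labeled particles during $[-T,T]$. A history has finitely many events, which are of two kinds. In a \emph{jump}, one particle moves along an edge of its torus and keeps its color. At a \emph{mark}, two specified particles share a position in $B$, and their colors are opposite both just before and just after. With respect to Lebesgue measure on the times of the events, a history $\omega$ has density
\begin{equation}\label{eqweight}
\Psi(\omega(-T))\,\Psi(\omega(T))\,\Big(\frac U2\Big)^{\#\text{marks}}\exp\Big(-\int_{-T}^Tdt\,W(\omega(t))\Big).
\end{equation}
Note that $W$ depends only on the positions.

Step 2: Draw time upwards. At each mark, cut the two world lines involved, join their two lower ends, and join their two upper ends. This decomposes the world lines into curves that are either closed or end at the times $\pm T$. The decomposition does not depend on the colors. Orient color $1$ upwards and color $2$ downwards. By the constraint at the marks, this orients each curve consistently.

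We have
\[
\rho_1-\rho_2=\sum_i\big(\mathbb P(x_i(0)=0,\sigma_i(0)=1)-\mathbb P(x_i(0)=0,\sigma_i(0)=2)\big).
\]
Suppose that the curve through particle $i$ at time $0$ is closed and all its positions lie in $B$. Exchanging the two colors along this curve respects all constraints, preserves \eqref{eqweight} and changes $\sigma_i(0)$. So these histories cancel. Any other curve, followed in the direction of its orientation, eventually leaves $B$ or reaches one of the times $\pm T$. We call the first such point its \emph{exit}. Dropping the remaining negative terms, we get
\begin{equation}\label{eqexit}
\rho_1-\rho_2\leq\sum_i\mathbb P\big(x_i(0)=0,\ \sigma_i(0)=1,\text{ the curve through this point has an exit}\big).
\end{equation}

Step 3: For a pair $(\omega,i)$ counted in \eqref{eqexit}, exchange the colors on the arc from particle $i$ at time $0$ to the exit, leaving $\omega(\pm T)$ unchanged. The constraints at the marks still hold, since the arc contains either both or neither of any two joined ends. The result is a history with two defects. At time $0$, particle $i$ changes from $(0,1)$ to $(0,2)$. At the time $t$ of the exit, some particle $j$ changes from $(z,2)$ to $(y,1)$, and there are three cases.
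\begin{enumerate}
\item The arc reaches $t=\pm T$. Then $y=z\in B$.
\item The arc leaves $B$ going upwards, through a jump of color $1$ from $z\in B$ to $y\notin B$. The defect replaces this jump.
\item The arc leaves $B$ going downwards, through a jump of color $2$ from $z\notin B$ to $y\in B$. Again the defect replaces the jump.
\end{enumerate}
This map preserves the density \eqref{eqweight}. It is injective, because the arc is recovered by following the curve upwards from the first defect until it meets the second.

Summed over $i$ and $j$, the two defects are the operators $a_{2,0}^*a_{1,0}$ and $a_{1,y}^*a_{2,z}$. By the Dyson series, the total weight of \emph{all} histories with such defects and with given $(y,z,t)$, $t>0$, is
\[
\langle\Psi,a_{1,y}^*a_{2,z}\,e^{-t\widetilde H}\,a_{2,0}^*a_{1,0}\Psi\rangle=e^{(\mu_1-\mu_2)t}\,\GG_1(y,-t)\GG_2(z,t).
\]
For $t<0$, the two operators appear in the opposite order, separated by $e^{-\abs t\widetilde H}$, and the right-hand side is the same. Adding up the three cases gives \eqref{eqcomparison}.
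\end{proof}

\section{Uniform Bound}

We return to a single ground state and prove that its Green functions decay to the condensate density at a polynomial rate, uniformly in the volume. The following lemma is the central estimate.

\begin{lemma}[Diffusive spreading]\label{lemmaspreading}
Let $G$ be $G^+$ or $G^-$, let $T>0$ and put $g\coloneqq G(0,T)$. Then
\begin{equation}\label{eqspreadlocal}
g-G(re_1,T)\leq\frac{6r}{\sqrt T}\,g\qquad\text{if }1\leq r\leq L/2\text{ and }T\leq L^2/16,
\end{equation}
and, for all $T>0$,
\begin{equation}\label{eqspreadglobal}
g-\frac1L\sum_{j\in\ZZ/L\ZZ}G(je_1,T)\leq\frac{L^2}{2T}\,g.
\end{equation}
\end{lemma}

\begin{proof}
We first treat $G=G^+$. A particle is created at the origin at time $0$ and removed at time $T$ with a weight $f$. We bound the excess charge in the layer $x_1=0$ from below by the left-hand sides above, and from above by a diffusive estimate.

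Let $f$ be the indicator function of the segment $\{je_1:\abs j<r\}$ or of the whole axis $\{je_1\}$. Put $\abs f\coloneqq\sum_yf(y)$ and $a(f)\coloneqq\sum_yf(y)a_y$.

Step 1: Let $X$ conserve the particle number, let $A$ raise it by one and let $A'$ lower it by one. Define
\[
\langle A';X;A\rangle_\tau\coloneqq
\begin{cases}
\langle\psi,A'e^{-TK}Ae^{\tau K}X\psi\rangle&\text{for }\tau<0,\\
\langle\psi,A'e^{-(T-\tau)K}Xe^{-\tau K}A\psi\rangle&\text{for }0<\tau<T,\\
\langle\psi,Xe^{-(\tau-T)K}A'e^{-TK}A\psi\rangle&\text{for }\tau>T.
\end{cases}
\]
Away from $0$ and $T$, the derivative of this function is $\langle A';[K,X];A\rangle_\tau$. Its jumps at $0$ and at $T$ are, respectively,
\begin{equation}\label{eqjumps}
\langle\psi,A'e^{-TK}[X,A]\psi\rangle\qquad\text{and}\qquad\langle\psi,[X,A']e^{-TK}A\psi\rangle.
\end{equation}
If $\langle\psi,X\psi\rangle=0$, it tends to zero exponentially as $\tau\to\pm\infty$, because $\psi$ is the only ground state with $N$ particles.

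The number of particles in layer $j$ and the current from layer $j$ to layer $j+1$ are
\[
\NN_j\coloneqq\sum_{x:\,x_1=j}n_x,\qquad J_j\coloneqq\sum_{x:\,x_1=j}\big(a_{x+e_1}^*a_x-a_x^*a_{x+e_1}\big).
\]
They satisfy $[K,\NN_j]=J_{j-1}-J_j$. Put
\[
h_j(\tau)\coloneqq\langle a(f);\NN_j-N/L;a_0^*\rangle_\tau,\qquad I_j(\tau)\coloneqq\langle a(f);J_j;a_0^*\rangle_\tau.
\]
The symmetry $x_1\mapsto-x_1$ gives $h_{-j}=h_j$ and $I_{-j-1}=-I_j$. Integrating the continuity equation from $\tau$ to $\infty$ and including the jump at $T$, we find for $0<\tau<T$ and $0\leq m<L/2$
\begin{equation}\label{eqcharge}
\sum_{\abs j\leq m}h_j(\tau)=\sum_{\abs j\leq m}f(je_1)G(je_1,T)+2\int_\tau^\infty d\tau'\,I_m(\tau').
\end{equation}
For such $\tau$ there are $N+1$ particles, so we also have
\begin{equation}\label{eqtotalcharge}
\sum_{j\in\ZZ/L\ZZ}h_j(\tau)=\sum_yf(y)G(y,T).
\end{equation}

Step 2: Fix $0\leq m<L/2$. We claim that there are functions $I_m^\pm\geq0$ such that
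\begin{equation}\label{eqgradient}
I_m=I_m^+-I_m^-,\qquad\abs{h_m-h_{m+1}}\leq I_m^++I_m^-.
\end{equation}
Let $\theta$ be the reflection $x_1\mapsto2m+1-x_1$ and let $\Lambda_-\coloneqq\{m-L/2<x_1\leq m\}$, which contains the origin. Lemma \ref{lemmapositivity} applies to this decomposition of $\Lambda$. Thus $e^{-tK}$ has nonnegative entries in the folded basis. So does $\psi$, since it is a positive multiple of $\lim_{t\to\infty}e^{-tK}(\sum_xs_x^*)^N\Omega$. A point $y\in\Lambda_-$ is at least as close to the origin as $\theta y$, and hence
\[
f_\pm(y)\coloneqq f(y)\pm f(\theta y)\geq0\qquad\text{for }y\in\Lambda_-.
\]
With $Z\coloneqq\sum_{x:\,x_1=m}s_x^*c_x$, the definitions \eqref{eqmodes} give
\begin{equation}\label{eqfolded}
\begin{aligned}
J_m&=\ii(Z+Z^*),&\NN_m-\NN_{m+1}&=\ii(Z-Z^*),\\
a_0^*&=\frac{s_0^*-\ii c_0^*}{\sqrt2},&a(f)&=\sum_{y\in\Lambda_-}\frac{f_+(y)s_y+\ii f_-(y)c_y}{\sqrt2}.
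\end{aligned}
\end{equation}
The reflection fixes $\psi$, $K$ and $s_x$ and changes the sign of $c_x$, so terms with an odd number of factors $c$ or $c^*$ vanish. For $X\in\{Z,Z^*\}$, this leaves
\[
\langle a(f);\ii X;a_0^*\rangle_\tau=\frac12\sum_{y\in\Lambda_-}f_+(y)\langle s_y;X;c_0^*\rangle_\tau-\frac12\sum_{y\in\Lambda_-}f_-(y)\langle c_y;X;s_0^*\rangle_\tau.
\]
Every bracket on the right is nonnegative, being built from vectors and matrices with nonnegative entries. By the first line of \eqref{eqfolded}, the claim \eqref{eqgradient} holds with
\[
I_m^+\coloneqq\frac12\sum_{y\in\Lambda_-}f_+(y)\langle s_y;Z+Z^*;c_0^*\rangle_\tau,\qquad
I_m^-\coloneqq\frac12\sum_{y\in\Lambda_-}f_-(y)\langle c_y;Z+Z^*;s_0^*\rangle_\tau.
\]

Step 3: Next we bound the time integrals of $I_m^\pm$. Consider
\[
D\coloneqq\sum_{x\in\Lambda_-}(n_x-n_{\theta x})=\sum_{x\in\Lambda_-}(s_x^*b_x+b_x^*s_x).
\]
Let $Z'$ be defined like $Z$ on the other boundary layer $x_1=m+1-L/2$ of $\Lambda_-$, and let $Y\coloneqq Z+Z^*+Z'+Z'^*$. Then $[K,D]=-2\ii Y$. Hence $\langle s_y;D;b_0^*\rangle_\tau$ has derivative $-2\langle s_y;Y;c_0^*\rangle_\tau$, and it vanishes at $\pm\infty$. Since $[D,b_0^*]=s_0^*$ and $[D,s_y]=-b_y$, its two jumps \eqref{eqjumps} add up to
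\[
\langle\psi,s_ye^{-TK}s_0^*\psi\rangle-\langle\psi,b_ye^{-TK}b_0^*\psi\rangle=2G(\theta y,T).
\]
In the same way, $\langle b_y;D;s_0^*\rangle_\tau$ has derivative $2\langle c_y;Y;s_0^*\rangle_\tau$, and its jumps add up to $-2G(\theta y,T)$. Therefore
\[
\int_\RR d\tau\,\langle s_y;Y;c_0^*\rangle_\tau=\int_\RR d\tau\,\langle c_y;Y;s_0^*\rangle_\tau=G(\theta y,T).
\]
The contributions of $Z'$ and $Z'^*$ are nonnegative. Dropping them and using \eqref{eqbasicG}, we obtain
\begin{equation}\label{eqtotalcurrent}
\int_\RR d\tau\,I_m^\pm(\tau)\leq\frac12\sum_{y\in\Lambda_-}f_\pm(y)G(\theta y,T)\leq\frac12\abs fg.
\end{equation}
Summing \eqref{eqgradient} over consecutive layers now gives
\begin{equation}\label{eqflat}
\int_0^Td\tau\,h_0(\tau)\leq\int_0^Td\tau\,h_j(\tau)+\abs j\abs fg\qquad\text{for }\abs j\leq L/2.
\end{equation}

Step 4: Let $f$ be the indicator function of the segment, so that $\abs f=2r-1$. For $m=0$, the function $f_-$ is the indicator function of the single point $(1-r)e_1$, whose mirror image is $re_1$. So \eqref{eqcharge} and \eqref{eqtotalcurrent} give, for $0<\tau<T$ and $0\leq m<L/2$,
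\[
h_0(\tau)\geq g-G(re_1,T),\qquad\sum_{\abs j\leq m}h_j(\tau)\leq2\abs fg.
\]
Averaging \eqref{eqflat} over $\abs j\leq m$ yields
\[
T\big(g-G(re_1,T)\big)\leq\frac{2T+m(m+1)}{2m+1}\abs fg.
\]
For $m=\lfloor\sqrt T\rfloor\leq L/4$, the fraction is at most $3\sqrt T$. This proves \eqref{eqspreadlocal}.

Now let $f$ be the indicator function of the axis. Then $\abs f=L$ and $f_-=0$, so $h_0(\tau)\geq g$ for $0<\tau<T$. Averaging \eqref{eqflat} over all $L$ layers and using \eqref{eqtotalcharge} proves \eqref{eqspreadglobal}.

Step 5: For $G=G^-$, we let $A$ lower and $A'$ raise the particle number, and we define
\[
h_j(\tau)\coloneqq-\langle a(f)^*;\NN_j-N/L;a_0\rangle_\tau,\qquad I_j(\tau)\coloneqq-\langle a(f)^*;J_j;a_0\rangle_\tau.
\]
Taking adjoints of the two outer operators reverses the signs of their commutators with $\NN_j$ and $D$, and it conjugates the factors $\ii$ in the second line of \eqref{eqfolded}. The minus signs in the definitions compensate for both changes. So \eqref{eqcharge}--\eqref{eqgradient}, \eqref{eqtotalcurrent} and \eqref{eqflat} hold as before, with $I_m^\pm$ formed from the nonnegative brackets $\langle s_y^*;Z+Z^*;c_0\rangle_\tau$ and $\langle c_y^*;Z+Z^*;s_0\rangle_\tau$. Step 4 is unchanged.
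\end{proof}

\begin{theorem}[Uniform bound for the Green functions]\label{theoremdecay}
Let $d\geq3$, $U>0$ and $\bar\rho>0$. Let $\alpha>0$ be such that
\begin{equation}\label{eqbeta}
\beta\coloneqq\frac d2-1-(d+1)\alpha>0.
\end{equation}
There is a constant $C$, depending only on $d$, $U$, $\bar\rho$ and $\alpha$, such that for all $L$ and all $N\leq\bar\rho V$,
\begin{equation}\label{eqdecay}
G^\pm(0,t)\leq(1+Ct^{-\alpha})\rho_0+Ct^{-\beta}\qquad\text{for }1\leq t\leq L^2/16.
\end{equation}
\end{theorem}

\begin{proof}
Write $G=G^\pm$ and $g(t)=G(0,t)$. By symmetry, Lemma \ref{lemmaspreading} holds in every coordinate direction. We use it for large momenta and the sum rule for small ones.

Step 1: Let $t\leq L^2/16$ and let $1\leq R\leq L/2$ be an integer. If $\abs{p_i}\geq2\pi/R$, then
\[
\frac1R\sum_{r=1}^R\cos(rp_i)\leq\frac1{R\abs{\sin(p_i/2)}}\leq\frac\pi{R\abs{p_i}}\leq\frac12.
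\]
Average \eqref{eqspreadlocal} over $1\leq r\leq R$ and sum over the $d$ directions. By \eqref{eqbasicG}, this gives
\[
\frac1V\sum_{\abs p_\infty\geq2\pi/R}\hat G(p,t)\leq\frac{12dR}{\sqrt t}\,g(t).
\]
There are at most $(2L/R+1)^d\leq3^dVR^{-d}$ other momenta, and to these we apply \eqref{eqsumrule}. For any $t'\geq t$, we obtain
\[
g(t)\leq g(t')+\frac{12dR}{\sqrt t}\,g(t)+3^dC_0\,t'R^{-d}.
\]
Note that $\alpha<1/2$. For $t\geq1$, we may choose $R=\lceil t^{1/2-\alpha}\rceil\leq2t^{1/2-\alpha}\leq L/2$ and get
\begin{equation}\label{eqrecursion}
(1-24dt^{-\alpha})\,g(t)\leq g(t')+3^dC_0\,t^{-\beta}\qquad\text{for }t\leq t'\leq t^{1+\alpha}.
\end{equation}

Step 2: If $t^\alpha<48d$, then \eqref{eqdecay} follows from \eqref{eqbasicG} by choosing $C$ large. Otherwise, put $t_k\coloneqq2^kt$, let $n\geq0$ be maximal with $t_n\leq L^2/16$, and put $t_*\coloneqq t_n^{1+\alpha}$. We apply \eqref{eqrecursion} to the pairs $(t_k,t_{k+1})$ for $k<n$ and then to $(t_n,t_*)$. Since $24dt_k^{-\alpha}\leq1/2$ and the series $\sum_kt_k^{-\alpha}$ and $\sum_kt_k^{-\beta}$ are geometric, this gives
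\begin{equation}\label{eqiterated}
g(t)\leq(1+Ct^{-\alpha})\,g(t_*)+Ct^{-\beta}.
\end{equation}
The left-hand side of \eqref{eqspreadglobal} equals $V^{-1}\sum_{p:\,p_1\neq0}\hat G(p,T)$. As $t_n>L^2/32$, we conclude that
\[
g(t_*)\leq\frac{\hat G(0,t_*)}V+\frac{dL^2}{2t_*}\,g(t_*)\leq\rho_0+\frac1V+16dt^{-\alpha}g(t_*).
\]
Finally, $1/V\leq t^{-d/2}\leq t^{-\beta}$. Inserting the resulting bound on $g(t_*)$ into \eqref{eqiterated} proves \eqref{eqdecay}.
\end{proof}

\section{Conclusion}

It remains to combine the two bounds. We call a sequence $(L_n,N_n)$ \emph{uncondensed with density $\rho$} if
\[
L_n\to\infty,\qquad N_n/L_n^d\to\rho,\qquad\rho_0(L_n,N_n)\to0.
\]
Along such a sequence, the chemical potentials are bounded, and the Green functions are uniformly bounded and uniformly Lipschitz in $t$, by \eqref{eqbasicG} and Lemma \ref{lemmasumrule}. After passing to a subsequence, we may therefore assume that the chemical potentials converge to a number in $[0,2U\rho]$ and that $G^\pm(x,t)\to G_\infty^\pm(x,t)$ for all $x\in\ZZ^d$ and $t\geq0$.

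\begin{lemma}[Square summability]\label{lemmaltwo}
Let $d\geq5$ and $1<\beta<d/2-1$. There is a constant $C$, depending only on $d$, $U$, $\bar\rho$ and $\beta$, such that the limits along any uncondensed sequence with density $\rho<\bar\rho$ satisfy
\begin{equation}\label{eqltwo}
\norm{G_\infty^\pm(\cdot,t)}_{\ell^2(\ZZ^d)}^2\leq C(1+t)^{1-\beta}\qquad\text{for all }t\geq0.
\end{equation}
\end{lemma}
\begin{proof}
In finite volume, Plancherel's identity and \eqref{eqsumrule} give, for $t\leq t'$,
\[
\sum_{x\in\Lambda}\abs{G^\pm(x,t)-G^\pm(x,t')}^2=\frac1V\sum_p\big(\hat G^\pm(p,t)-\hat G^\pm(p,t')\big)^2\leq C_0(t'-t)\,G^\pm(0,t).
\]
By Fatou's lemma, this bound passes to the limit. Theorem \ref{theoremdecay}, with $\alpha$ determined by \eqref{eqbeta}, shows that $G_\infty^\pm(x,t)\leq G_\infty^\pm(0,t)\leq Ct^{-\beta}$ for $t\geq1$. In particular, $G_\infty^\pm(x,t)\to0$ as $t\to\infty$, and so for $t\geq1$
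\[
\norm{G_\infty^\pm(\cdot,t)}_{\ell^2}\leq\sum_{k\geq0}\norm{G_\infty^\pm(\cdot,2^kt)-G_\infty^\pm(\cdot,2^{k+1}t)}_{\ell^2}\leq C\sum_{k\geq0}(2^kt)^{(1-\beta)/2}.
\]
This is \eqref{eqltwo} for $t\geq1$. For $t<1$, we use the first bound once more with $t'=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremBEC}]
Let $\EE$ be the set of densities of uncondensed sequences. It is closed by a diagonal argument, and by definition the $\liminf$ in the theorem is positive for $\rho\notin\EE$. We have to bound the dimension of $\EE$.

Fix $\bar\rho>0$ and $1<\beta<d/2-1$. For each $\rho\in\EE\cap[0,\bar\rho)$, choose an uncondensed sequence along which the limits above exist, and call its limiting chemical potential $\mu(\rho)\in[0,2U\bar\rho]$.

Take $\rho,\rho'\in\EE\cap[0,\bar\rho)$ and apply Theorem \ref{theoremcomparison} to the $n$-th members of the two sequences. First let $n\to\infty$ with $B$ and $T$ fixed. By bounded convergence, \eqref{eqcomparison} holds for the limiting quantities. Then let $r\to\infty$. By the Cauchy--Schwarz inequality, the sum over $\partial B$ is at most
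\[
2d\,\norm{\GG_1(\cdot,-t)}_{\ell^2(\{\abs y_\infty\geq r\})}\norm{\GG_2(\cdot,t)}_{\ell^2(\ZZ^d)}.
\]
By Lemma \ref{lemmaltwo}, this is bounded uniformly in $r$ and $t$ and tends to zero for each $t$. So the integral in \eqref{eqcomparison} disappears in the limit. We estimate the terms with $t=\pm T$ by the Cauchy--Schwarz inequality and \eqref{eqltwo}. Since the roles of $\rho$ and $\rho'$ can be exchanged, we arrive at
\[
\abs{\rho-\rho'}\leq Ce^{\abs{\mu(\rho)-\mu(\rho')}T}\,T^{1-\beta}\qquad\text{for all }T>0.
\]
Choose $T=1/\abs{\mu(\rho)-\mu(\rho')}$, or let $T\to\infty$ if the chemical potentials agree. This gives
\begin{equation}\label{eqholder}
\abs{\rho-\rho'}\leq C\abs{\mu(\rho)-\mu(\rho')}^{\beta-1}.
\end{equation}

Now divide $[0,2U\bar\rho]$ into $k$ intervals of equal length and group the densities according to the interval that contains $\mu(\rho)$. By \eqref{eqholder}, this covers $\EE\cap[0,\bar\rho)$ by $k$ sets of diameter at most $Ck^{1-\beta}$. As $k$ is arbitrary, the Hausdorff dimension of $\EE\cap[0,\bar\rho)$ is at most $1/(\beta-1)$. Letting $\beta\to d/2-1$ and $\bar\rho\to\infty$ shows that the dimension of $\EE$ is at most $2/(d-4)$, which is less than one for $d\geq7$.
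\end{proof}

The second main result needs only the uniform bound and the sum rule.

\begin{proof}[Proof of Theorem \ref{theoremIR}]
The sum is empty for $P<2\pi/L$, and the left-hand side is always at most $\bar\rho$. So we may assume $2\pi/L\leq P\leq1$. Then $t\coloneqq P^{-2}$ lies in $[1,L^2/16]$, and there are at most $CVP^d$ momenta with $\abs p\leq P$. Choose $\alpha=(d-2)/(2d+4)$ in Theorem \ref{theoremdecay}, for which $\beta=\alpha$. Since $\gamma(p)=\hat G^-(p,0)$, the bounds \eqref{eqsumrule} and \eqref{eqdecay} give
\[
\frac1V\sum_{\abs p\leq P}\gamma(p)\leq G^-(0,t)+CtP^d\leq\rho_0+CP^{2\alpha}+CP^{d-2}.
\]
The term $p=0$ on the left equals $\rho_0$, and the claim follows.
\end{proof}

\begin{remark}
Whether Theorem \ref{theoremBEC} holds for $2\leq d\leq6$ remains open. Theorem \ref{theoremcomparison} and Lemma \ref{lemmaspreading} are valid in every dimension, and \eqref{eqholder} is valid for $d\geq5$. In any dimension, $\EE$ would have measure zero if the limits along uncondensed sequences satisfied $\norm{G_\infty^\pm(\cdot,t)}_{\ell^2}^2\leq C(1+t)^{-1-\epsilon}$ for some $\epsilon>0$, locally uniformly in the density. Our estimate is probably not optimal. The sum rule has the right order at the tip of a Mott lobe, where the excitations are expected to have a linear dispersion, whereas diffusive spreading is the right behavior at the sides of the lobe. The proof allows for both worst cases at once.
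\end{remark}

\begin{remark}
The assumption that the interaction is on-site enters through Lemma \ref{lemmapositivity} and the representation \eqref{eqHtilde}. Both fail for a general pair potential. The argument therefore says nothing about condensation at strong coupling in the continuum gas, for which the functional of \cite{NRS,Oldenburg} was introduced.
\end{remark}

\end{document}
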